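\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbf H}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\inner}[2]{\left\langle #1,#2\right\rangle}

\title{The Sharp Simons Pinching Theorem in Arbitrary Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an $n$-dimensional closed minimal submanifold of the unit sphere $\mathbb S^{n+p}$, with second fundamental form $A$. We prove that if $n\ge6$ and $|A|^2\le n$, then $M$ is either totally geodesic or a Clifford hypersurface of a totally geodesic $\mathbb S^{n+1}$. The constant $n$ is optimal for every $p$, and nothing is assumed about the normal bundle. The theorem follows from a sharp integral inequality for submanifolds with parallel mean curvature in space forms. As an application, we classify the closed spherical self-shrinkers of dimension $n\ge6$ with $|A|^2\le\frac2n|\HH|^2$.
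\end{abstract}

\maketitle

\section{Introduction}

Minimal submanifolds of spheres are the links of minimal cones. They are also the simplest compact singularity models of the mean curvature flow: if $M^n$ is minimal in the unit sphere $\mathbb S^{n+p}$, then its dilation by $\sqrt{n/\lambda}$ solves the self-shrinker equation $\HH=-\lambda x^\perp$. The basic examples are the totally geodesic spheres and the Clifford hypersurfaces
$$
  \mathcal C_{k,n-k}=\mathbb S^k\left(\sqrt{\tfrac kn}\right)\times\mathbb S^{n-k}\left(\sqrt{\tfrac{n-k}n}\right)\subset\mathbb S^{n+1},\qquad 1\le k\le n-1,
$$
whose second fundamental forms satisfy $|A|^2=n$. The pinching problem asks how small $\max|A|^2$ can be when $M$ is closed and not totally geodesic.

For hypersurfaces the answer is $n$. Simons \cite{Simons} proved that the bound $|A|^2\le n/(2-\frac1p)$ forces $A\equiv0$ or equality everywhere. Chern--do Carmo--Kobayashi \cite{CDK}, and Lawson \cite{Lawson} for $p=1$, showed that equality occurs only for the Clifford hypersurfaces and for the Veronese surface in $\mathbb S^4$. Extensions to parallel mean curvature were obtained by Xu \cite{Xu}, Alencar--do Carmo \cite{AdC} and Santos \cite{Santos}.

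When $p\ge2$, the Simons identity contains a normal curvature term of unfavorable sign. Li--Li \cite{LiLi} and Chen--Xu \cite{ChenXu} obtained the pinching constant $\frac{2n}3$ for all $p$. The Veronese surface shows that this is optimal for $n=2$. For $n\ge3$ it has been a long-standing question whether the hypersurface constant $n$ is valid in every codimension. Lu \cite{Lu} proved rigidity under the stronger condition $|A|^2+\lambda_2\le n$, where $\lambda_2$ is the second largest eigenvalue of the Gram matrix of the shape operators. Recently, Li--Zhao \cite{LiZhao} found an explicit gap just above $\frac{2n}3$; see Lei \cite{Lei} and Xu--Zhao \cite{XuZhao} for further work on this constant. To our knowledge, the constant $n$ has not been reached in any dimension, even for $p=2$.

The same term limits the rigidity theory of self-shrinkers. Impera--Rimoldi--Ruatta \cite{IRR} classified proper self-shrinkers under $\frac4{3n}$-pinching. Building on the Ricci pinching theorem of Ejiri \cite{Ejiri} and on work of Li--Wei \cite{LiWei}, Li--Xu \cite{LiXu} classified complete self-shrinkers with $n\ge4$ and $\operatorname{Ric}\ge\frac{n-2}{n^2}|\HH|^2g$, assuming a bound on the normal curvature in Euclidean codimension at least three. The trace of their Ricci condition is $|A|^2\le\frac2n|\HH|^2$. For a self-shrinker that lies in a sphere centered at the origin, this traced condition is exactly the bound $|A|^2\le n$ in the unit sphere.

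The purpose of this paper is to solve the pinching problem in all dimensions $n\ge6$. Throughout, submanifolds are immersed and connected, and need not be orientable.

\begin{theorem}\label{thm:minimal}
Let $x:M^n\to\mathbb S^{n+p}$ be a closed minimal submanifold with $n\ge6$ and $p\ge1$. Suppose that
$$
  |A|^2\le n
$$
holds on $M$. Then $x(M)$ is one of the following:
\begin{enumerate}
\item[\textup{(i)}] A totally geodesic sphere $\mathbb S^n$;
\item[\textup{(ii)}] A Clifford hypersurface $\mathcal C_{k,n-k}$ in a totally geodesic $\mathbb S^{n+1}$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:minimal} is a consequence of an integral inequality that requires no pinching assumption. Let $\mathbb F^{n+p}(c)$ be the simply connected space form of curvature $c$. For a submanifold with mean curvature vector $\HH=\tr A$ and trace-free shape operators $\mathring A^\alpha$, put
$$
  S=|\mathring A|^2,\qquad
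  \mathring A_\HH=\sum_\alpha H^\alpha\mathring A^\alpha,\qquad
  E=\sum_\alpha(\mathring A^\alpha)^2,\qquad
  \mathring E=E-\frac Sn\Id,
$$
and
$$
  \Lambda=nc+\frac{|\HH|^2}n-\frac{n-2}{\sqrt{n(n-1)}}\,|\mathring A_\HH|.
$$
For a minimal submanifold of the unit sphere, $S=|A|^2$, $\Lambda=n$, and $-\mathring E$ is the trace-free Ricci tensor.

\begin{theorem}\label{thm:integral}
Let $x:M^n\to\mathbb F^{n+p}(c)$ be a closed submanifold with parallel mean curvature vector and $n\ge6$. Set $\theta_n=4$ for $n=6,7$ and $\theta_n=3$ for $n\ge8$. Then
\begin{equation}\label{eq:main}
  \int_M(S-\Lambda)\left(S^2+\theta_n|\mathring E|^2\right)d\mu\ge0.
\end{equation}
If equality holds, and in particular if $S\le\Lambda$ on $M$, then $x(M)$ is either a totally umbilical sphere or a standard product $\mathbb S^k(r_1)\times\mathbb S^{n-k}(r_2)$ in a totally umbilical $(n+1)$-sphere. In the second case, either the product is minimal in that sphere or $k\in\{1,n-1\}$.
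\end{theorem}

Thus the condition $S\le\Lambda$, which is the sharp one for hypersurfaces \cite{AdC,Xu}, suffices in every codimension. In dimensions four and five our argument does not reach the constant $n$, and it gives the following.

\begin{theorem}\label{thm:low}
Let $x:M^n\to\mathbb S^{n+p}$ be a closed minimal submanifold. If $n=4$ and $|A|^2\le\frac{16}5$, or if $n=5$ and $|A|^2\le\frac{50}{11}$, then $M$ is totally geodesic.
\end{theorem}

\begin{remark}
The Clifford hypersurfaces show that the constant in Theorem \ref{thm:minimal} is optimal for every $p$. Some restriction on $n$ is necessary. The Veronese surface has $|A|^2=\frac43<2$, and the standard embedding $\mathbb{CP}^2\subset\mathbb S^7$ has $|A|^2=4=n$ without being a hypersurface. We do not determine the optimal constant for $n=3,4,5$.

By the Gauss equation, Ejiri's condition $\operatorname{Ric}\ge(n-2)g$ implies $|A|^2\le n$. Hence, for $n\ge6$, Theorem \ref{thm:minimal} contains the rigidity theorems of both Ejiri \cite{Ejiri} and Lu \cite{Lu}.
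\end{remark}

For spherical self-shrinkers, the Ricci and normal curvature hypotheses can therefore be replaced by one scalar inequality.

\begin{corollary}\label{cor:shrinker}
Let $x:M^n\to\R^{n+p}$ be a closed self-shrinker, $\HH=-\lambda x^\perp$ with $\lambda>0$ and $n\ge6$. Assume either that $|\HH|^2\ge n\lambda$, or that $|\HH|>0$ and $\HH/|\HH|$ is parallel in the normal bundle. If
$$
  |A|^2\le\frac2n|\HH|^2,
$$
then, up to an orthogonal transformation, $x(M)$ is $\mathbb S^n\left(\sqrt{\frac n\lambda}\right)$ or $\mathbb S^k\left(\sqrt{\frac k\lambda}\right)\times\mathbb S^{n-k}\left(\sqrt{\frac{n-k}\lambda}\right)$ for some $1\le k\le n-1$.
\end{corollary}

The matrix inequality of Li--Li is sharp in every dimension, with equality for two shape operators supported on a common $2$-plane. So no pointwise estimate of the reaction term in the Simons identity can pass $\frac{2n}3$. When $n$ is large, however, such a configuration is far from Einstein, and this is detected by the classical Bochner formula for symmetric $2$-tensors (cf.\ \cite{BergerEbin}) applied to $E$. For hypersurfaces, integral identities of this degree go back to the work of Peng--Terng \cite{PengTerng} on the second gap. A different integration by parts, against the normal curvature, is used in \cite{LiZhao}. Section~2 shows that the gradient terms of the Bochner formula are absorbed by those of the Simons identity multiplied by $S$. Section~3 shows that its curvature term dominates the excess produced by the normal curvature. The theorems are proved in Section~4.

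\section{Preliminaries and auxiliary results}

Let $x:M^n\to\mathbb F^{n+p}(c)$, $n\ge3$, be a closed submanifold with $\nabla^\perp\HH=0$. We work in local orthonormal frames, with tangent indices $1\le i,j,k,\ldots\le n$ and normal indices $n+1\le\alpha,\beta,\ldots\le n+p$. Thus
$$
  H^\alpha=\tr A^\alpha,\qquad \mathring A^\alpha=A^\alpha-\frac{H^\alpha}n\Id .
$$
Matrices carry the Hilbert--Schmidt inner product. We write
$$
  |\sigma|^2=\sum_{\alpha,\beta}\inner{\mathring A^\alpha}{\mathring A^\beta}^2,\qquad
  \rho^\perp=\sum_{\alpha,\beta}|[\mathring A^\alpha,\mathring A^\beta]|^2 .
$$
The two algebraic quantities to be compared are
\begin{equation}\label{eq:GammaZ}
\begin{aligned}
  \Gamma&=|\sigma|^2+\rho^\perp-S^2,\\
  Z&=S|\mathring E|^2-\sum_\alpha\inner{\mathring A^\alpha}{\mathring E}^2-\frac12\sum_\alpha|[\mathring A^\alpha,\mathring E]|^2 .
\end{aligned}
\end{equation}
Note that $\Gamma=0$ for a hypersurface.

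For $i\ne j$, the Gauss equation reads
\begin{equation}\label{eq:gauss}
  R_{ijij}=c+\frac{|\HH|^2}{n^2}+\frac{(\mathring A_\HH)_{ii}+(\mathring A_\HH)_{jj}}n
  +\sum_\alpha\left(\mathring A^\alpha_{ii}\mathring A^\alpha_{jj}-(\mathring A^\alpha_{ij})^2\right).
\end{equation}
Since $\HH$ is parallel, $\nabla\mathring A=\nabla A$. By the Codazzi equation, the components $A^\alpha_{ijk}$ of this tensor are symmetric in $i,j,k$, and $\sum_iA^\alpha_{iik}=0$. By the Ricci equation, $\mathring A_\HH$ commutes with every $\mathring A^\alpha$, and hence with $\mathring E$. The Simons identity \cite{Simons,Santos} takes the form
\begin{equation}\label{eq:simons}
  \frac12\Delta S=|\nabla A|^2+\left(nc+\frac{|\HH|^2}n\right)S+\tr(\mathring A_\HH E)-S^2-\Gamma .
\end{equation}
The next lemma is needed only when $\HH\ne0$.

\begin{lemma}[Santos \cite{Santos}]\label{lem:santos}
If $X$ and $F$ are commuting trace-free symmetric $n\times n$ matrices, then
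$$
  |\tr(XF^2)|\le\frac{n-2}{\sqrt{n(n-1)}}\,|X|\,|F|^2 .
$$
\end{lemma}

To describe the gradient terms, define
$$
  N_{ijk}=\sum_{\alpha,l}\mathring A^\alpha_{il}A^\alpha_{ljk},\qquad w_k=\sum_iN_{iik}=\frac12\nabla_kS .
$$
The tensor $N$ is symmetric in its last two indices, and $\sum_jN_{ijj}=0$. We decompose it orthogonally as
$$
  N=N'+N'',\qquad N'_{ijk}=\frac13\left(N_{ijk}+N_{jki}+N_{kij}\right).
$$
Then $N'$ is totally symmetric, and the cyclic sum of $N''$ vanishes.

Apply Lemma \ref{lem:santos} to each term of $\tr(\mathring A_\HH E)=\sum_\alpha\tr\bigl(\mathring A_\HH(\mathring A^\alpha)^2\bigr)$. Multiplying \eqref{eq:simons} by $S$ and integrating by parts, we get
\begin{equation}\label{eq:first}
  \int_M\left(S|\nabla A|^2+2|w|^2\right)d\mu\le\int_M\left(S\Gamma+(S-\Lambda)S^2\right)d\mu .
\end{equation}
The second integral formula comes from the tensor $E$.

\begin{lemma}\label{lem:bochner}
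With the notation above,
\begin{equation}\label{eq:second}
  \int_M\left(|w|^2-4|N'|^2+\frac12|N''|^2\right)d\mu\ge\int_M\left(Z+(\Lambda-S)|\mathring E|^2\right)d\mu .
\end{equation}
\end{lemma}

\begin{proof}
Write $E_{ijk}=\nabla_kE_{ij}$, and consider the vector field with components
$$
  V_k=\sum_{i,j}\left(E_{ij}E_{ikj}-E_{ik}E_{ijj}\right).
$$
At a given point, choose a frame in which $\mathring E=\operatorname{diag}(\varepsilon_1,\ldots,\varepsilon_n)$. The Ricci identity gives
\begin{equation}\label{eq:divV}
\begin{aligned}
  \operatorname{div}V
  &=\sum_{i,j,k}E_{ijk}E_{ikj}-|\operatorname{div}E|^2+\sum_{i,j,k}E_{ij}\left(E_{ikjk}-E_{ikkj}\right)\\
  &=\sum_{i,j,k}E_{ijk}E_{ikj}-|\operatorname{div}E|^2+\sum_{i<j}R_{ijij}(\varepsilon_i-\varepsilon_j)^2 .
\end{aligned}
\end{equation}

We first evaluate the gradient terms. Differentiating the definition of $E$, we find
$$
  E_{ijk}=N_{ijk}+N_{jik}=2N'_{ijk}-N''_{kij},\qquad \operatorname{div}E=w .
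$$
Pairing the vanishing cyclic sum of $N''$ with $N''$ shows that $\sum N''_{kij}N''_{jik}=-\frac12|N''|^2$. Moreover, $N''$ is orthogonal to every totally symmetric tensor. Therefore
\begin{equation}\label{eq:cross}
  \sum_{i,j,k}E_{ijk}E_{ikj}=4|N'|^2-\frac12|N''|^2 .
\end{equation}

We next evaluate the curvature term. Since $\sum_i\varepsilon_i=0$, every trace-free symmetric matrix $X$ satisfies
$$
\begin{gathered}
  \sum_{i<j}(\varepsilon_i-\varepsilon_j)^2=n|\mathring E|^2,\qquad
  \sum_{i<j}(X_{ii}+X_{jj})(\varepsilon_i-\varepsilon_j)^2=n\tr(X\mathring E^2),\\
  \sum_{i<j}X_{ii}X_{jj}(\varepsilon_i-\varepsilon_j)^2=-\inner X{\mathring E}^2,\qquad
  \sum_{i<j}X_{ij}^2(\varepsilon_i-\varepsilon_j)^2=\frac12|[X,\mathring E]|^2 .
\end{gathered}
$$
Substituting \eqref{eq:gauss} and using Lemma \ref{lem:santos}, we obtain
$$
\begin{aligned}
  \sum_{i<j}R_{ijij}(\varepsilon_i-\varepsilon_j)^2
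  &=Z+\left(nc+\frac{|\HH|^2}n-S\right)|\mathring E|^2+\tr(\mathring A_\HH\mathring E^2)\\
  &\ge Z+(\Lambda-S)|\mathring E|^2 .
\end{aligned}
$$
The lemma follows by integrating \eqref{eq:divV}.
\end{proof}

For $\theta>0$, subtracting $\theta$ times \eqref{eq:second} from \eqref{eq:first} gives
\begin{equation}\label{eq:combined}
  \int_M\mathcal G_\theta\,d\mu+\int_M(\theta Z-S\Gamma)\,d\mu
  \le\int_M(S-\Lambda)\left(S^2+\theta|\mathring E|^2\right)d\mu,
\end{equation}
where
$$
  \mathcal G_\theta=S|\nabla A|^2-(\theta-2)|w|^2+4\theta|N'|^2-\frac\theta2|N''|^2 .
$$
The following lemma shows that $\mathcal G_\theta$ has a sign in every codimension.

\begin{lemma}\label{lem:gradient}
Suppose that $\theta=3$, or that $\theta=4$ and $n\le8$. Then $\mathcal G_\theta\ge0$, and $\mathcal G_\theta$ vanishes only at points where $S|\nabla A|^2=0$.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{eq:N-bounds}
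  |N''|^2\le\frac49S|\nabla A|^2,\qquad |w|^2+\frac32|N''|^2\le S|\nabla A|^2 .
\end{equation}
The left-hand sides are squares of seminorms of $N$, and $N$ is the sum over $\alpha$ of the tensors $N^\alpha_{ijk}=\sum_l\mathring A^\alpha_{il}A^\alpha_{ljk}$. Put $T^\alpha=(A^\alpha_{ijk})$. Since $\sum_\alpha|\mathring A^\alpha||T^\alpha|\le\sqrt S\,|\nabla A|$, the triangle inequality reduces \eqref{eq:N-bounds} to the case of a single normal index.

So let $N_{ijk}=a_iT_{ijk}$, where $T$ is totally symmetric and $\sum_ia_i^2=1$. Then $N'_{ijk}=\frac13(a_i+a_j+a_k)T_{ijk}$, and
$$
  |N''|^2=\frac19\sum_{i,j,k}\left[(a_i-a_j)^2+(a_j-a_k)^2+(a_k-a_i)^2\right]T_{ijk}^2 .
$$
The bracket is at most $3$ if $i,j,k$ are distinct, at most $4$ if exactly two of them agree, and zero if all three agree. Set
$$
  \tau_1=\sum_kT_{kkk}^2,\qquad \tau_2=\sum_{i\ne k}T_{iik}^2,\qquad \tau_3=\sum_{i,j,k\text{ distinct}}T_{ijk}^2,
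$$
so that $|T|^2=\tau_1+3\tau_2+\tau_3$. Then
$$
  |N''|^2\le\frac43\tau_2+\frac13\tau_3,\qquad
  |w|^2=\sum_k\Bigl(\sum_ia_iT_{iik}\Bigr)^2\le\tau_1+\tau_2 .
$$
Both inequalities in \eqref{eq:N-bounds} follow.

We return to the full tensor $N$. The trace of $N'$ is $\frac23w$. A totally symmetric $3$-tensor $U$ with trace $u$ satisfies $|U|^2\ge\frac3{n+2}|u|^2$, as one sees by expanding the squared norm of $U_{ijk}-\frac1{n+2}(\delta_{ij}u_k+\delta_{jk}u_i+\delta_{ki}u_j)$. Hence
\begin{equation}\label{eq:trace}
  |N'|^2\ge\frac4{3(n+2)}|w|^2 .
\end{equation}

If $\theta=3$, the second inequality in \eqref{eq:N-bounds} gives $\mathcal G_3\ge12|N'|^2\ge0$. Where $\mathcal G_3=0$, we have $N'=0$ and hence $w=0$. The first inequality then gives $0=\mathcal G_3\ge\frac13S|\nabla A|^2$.

If $\theta=4$ and $n\le8$, then \eqref{eq:trace} gives $16|N'|^2\ge2|w|^2$. Consequently
$$
  \mathcal G_4\ge S|\nabla A|^2-2|N''|^2\ge\frac19S|\nabla A|^2 .\qedhere
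$$
\end{proof}

\section{Algebraic estimates for the normal curvature}

This section compares the quantities $\Gamma$ and $Z$ of \eqref{eq:GammaZ} for an arbitrary finite family of trace-free symmetric $n\times n$ matrices, $n\ge3$. We begin with two facts about a single matrix. The first is a variant of \cite[Lemma~1]{CDK}.

\begin{lemma}\label{lem:one-matrix}
Let $B$ be trace-free and symmetric, with $|B|=1$. Put
$$
  t=\tr B^3,\qquad Q=B^2-tB-\frac1n\Id,\qquad q=|Q|^2=\tr B^4-t^2-\frac1n .
$$
\begin{enumerate}
\item[\textup{(i)}] For every symmetric matrix $F$ and every $s\in\R$,
$$
  |F|^2-\inner BF^2-\frac12|[B,F]|^2\ge2s\inner FQ-s^2q .
$$
\item[\textup{(ii)}] One has $t^2+2q\le1-\frac2n$, and the inequality is strict if $q=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $B=\operatorname{diag}(b_1,\ldots,b_n)$. The left-hand side in (i) is the quadratic form
$$
  \mathcal B(F,F)=\Bigl[\sum_iF_{ii}^2-\Bigl(\sum_ib_iF_{ii}\Bigr)^2\Bigr]
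  +\sum_{i\ne j}\Bigl(1-\frac12(b_i-b_j)^2\Bigr)F_{ij}^2 .
$$
It is nonnegative, by the Cauchy--Schwarz inequality and the bound $(b_i-b_j)^2\le2$. The matrix $Q$ commutes with $B$ and is orthogonal to $B$, so $\mathcal B(F,Q)=\inner FQ$ for all $F$. Expanding $\mathcal B(F-sQ,F-sQ)\ge0$ proves (i).

For (ii), let $f_m=\sum_ib_i^m$. Direct expansion gives
$$
  f_2^3-2f_2f_4+f_3^2=\sum_{i<j}b_i^2b_j^2(b_i+b_j)^2+6\sum_{i<j<k}b_i^2b_j^2b_k^2\ge0 .
$$
Since $f_2=1$, this says that $t^2+2q=2f_4-f_3^2-\frac2n\le1-\frac2n$. In case of equality, $B$ has at most two nonzero eigenvalues. As $B$ is trace-free, we then have $t=0$, and so $2q=1-\frac2n>0$.
\end{proof}

We can now prove the main pointwise estimate.

\begin{proposition}\label{prop:algebra}
Let $\theta\in\{3,4\}$, and set
$$
  \delta=1-\frac4n-\frac{2(n-2)}{\theta n}
  =\begin{cases}\dfrac{n-8}{3n},&\theta=3,\\[2ex] \dfrac{n-6}{2n},&\theta=4.\end{cases}
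$$
Then
\begin{equation}\label{eq:algebra}
  \theta Z-S\Gamma\ge\delta\,S\left(S^2-|\sigma|^2\right).
\end{equation}
If $\delta\ge0$, then $\theta Z\ge S\Gamma$. If in addition $S>0$ and $\theta Z=S\Gamma$, then all the $\mathring A^\alpha$ are multiples of a single matrix, which has exactly two distinct eigenvalues.
\end{proposition}

\begin{proof}
All quantities involved are invariant under orthogonal changes of the normal frame, and \eqref{eq:algebra} is homogeneous. We may therefore assume that $S=1$ and that the $\mathring A^\alpha$ are mutually orthogonal. After discarding those that vanish, write
$$
  \mathring A^\alpha=\sqrt{s_\alpha}\,B_\alpha,\qquad s_\alpha>0,\qquad\sum_\alpha s_\alpha=1,
$$
where the $B_\alpha$ are orthonormal. Let $t_\alpha,Q_\alpha,q_\alpha$ be associated with $B_\alpha$ as in Lemma \ref{lem:one-matrix}. Since $1-|\sigma|^2=\sum_{\alpha\ne\beta}s_\alpha s_\beta$, we have
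\begin{equation}\label{eq:Gamma-pairs}
  \Gamma=\sum_{\alpha\ne\beta}s_\alpha s_\beta\left(|[B_\alpha,B_\beta]|^2-1\right).
\end{equation}
Here and below, the sums run over ordered pairs.

We first bound $Z$ from below by a sum over pairs. By definition,
$$
  Z=\sum_\alpha s_\alpha\left(|\mathring E|^2-\inner{B_\alpha}{\mathring E}^2-\frac12|[B_\alpha,\mathring E]|^2\right).
$$
Apply Lemma \ref{lem:one-matrix}(i) to each term, with $F=\mathring E$ and $s=2/\theta$. The matrices $Q_\alpha$ are trace-free, and $E=\sum_\beta s_\beta B_\beta^2$. Hence
\begin{equation}\label{eq:Z-pairs}
  \theta Z\ge\sum_{\alpha,\beta}s_\alpha s_\beta\left(4\inner{B_\beta^2}{Q_\alpha}-\frac4\theta q_\alpha\right).
\end{equation}

For $\beta=\alpha$, we have $\inner{B_\alpha^2}{Q_\alpha}=q_\alpha$. For $\beta\ne\alpha$, put $u_{\alpha\beta}=\tr(B_\alpha B_\beta^2)$. Then
$$
\begin{aligned}
  4\inner{B_\beta^2}{Q_\alpha}
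  &=4\tr(B_\alpha^2B_\beta^2)-4t_\alpha u_{\alpha\beta}-\frac4n\\
  &=|[B_\alpha,B_\beta]|^2+|B_\alpha B_\beta+B_\beta B_\alpha|^2-4t_\alpha u_{\alpha\beta}-\frac4n .
\end{aligned}
$$
The inner products of $B_\alpha B_\beta+B_\beta B_\alpha$ with $B_\beta$ and $B_\alpha$ are $2u_{\alpha\beta}$ and $2u_{\beta\alpha}$, respectively. By Bessel's inequality,
$$
  |B_\alpha B_\beta+B_\beta B_\alpha|^2\ge4u_{\alpha\beta}^2+4u_{\beta\alpha}^2 .
$$
The weights $s_\alpha s_\beta$ are symmetric, so
$$
\begin{aligned}
  \sum_{\alpha\ne\beta}s_\alpha s_\beta\left(|B_\alpha B_\beta+B_\beta B_\alpha|^2-4t_\alpha u_{\alpha\beta}\right)
  &\ge\sum_{\alpha\ne\beta}s_\alpha s_\beta\left(8u_{\alpha\beta}^2-4t_\alpha u_{\alpha\beta}\right)\\
  &\ge-\frac12\sum_{\alpha\ne\beta}s_\alpha s_\beta\,t_\alpha^2 .
\end{aligned}
$$
We insert these estimates into \eqref{eq:Z-pairs} and subtract \eqref{eq:Gamma-pairs}. The commutators cancel, and we are left with
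\begin{equation}\label{eq:reduced}
  \theta Z-\Gamma\ge\left(4-\frac4\theta\right)\sum_\alpha s_\alpha^2q_\alpha
  +\sum_\alpha s_\alpha(1-s_\alpha)\left[1-\frac4n-\frac12t_\alpha^2-\frac4\theta q_\alpha\right].
\end{equation}
Since $\theta\le4$, Lemma \ref{lem:one-matrix}(ii) gives
$$
  \frac12t_\alpha^2+\frac4\theta q_\alpha\le\frac2\theta\left(t_\alpha^2+2q_\alpha\right)\le\frac{2(n-2)}{\theta n}.
$$
Each bracket in \eqref{eq:reduced} is therefore at least $\delta$. As $\sum_\alpha s_\alpha(1-s_\alpha)=1-|\sigma|^2\ge0$, this proves \eqref{eq:algebra}, and shows that $\theta Z\ge\Gamma$ when $\delta\ge0$.

Finally, suppose that $\delta\ge0$, so that $n\ge6$, and that $\theta Z=\Gamma$. All terms on the right-hand side of \eqref{eq:reduced} are nonnegative, so they all vanish. In particular, $q_\alpha=0$ for every $\alpha$. By the strict inequality in Lemma \ref{lem:one-matrix}(ii), each bracket is then greater than $\frac{n-6}{2n}\ge0$. It follows that $s_\alpha=1$, so there is only one matrix $B_\alpha$. It is nonzero, trace-free, and satisfies the quadratic equation $Q_\alpha=0$. Hence it has exactly two distinct eigenvalues.
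\end{proof}

\section{Proofs of the main theorems}

We now apply \eqref{eq:combined}. Lemma \ref{lem:gradient} controls the first integral on its left-hand side, and Proposition \ref{prop:algebra} controls the second.

\begin{proof}[Proof of Theorem \ref{thm:integral}]
Take $\theta=\theta_n$. Then Lemma \ref{lem:gradient} applies, and the constant $\delta$ of Proposition \ref{prop:algebra} is nonnegative. Both integrands on the left-hand side of \eqref{eq:combined} are therefore nonnegative, which proves \eqref{eq:main}. If $S\le\Lambda$ on $M$, the integrand in \eqref{eq:main} is nonpositive, so equality holds.

Assume now that equality holds in \eqref{eq:main}. Then $\mathcal G_\theta\equiv0$ and $\theta Z\equiv S\Gamma$. By Lemma \ref{lem:gradient}, $\nabla A=0$ wherever $S>0$. Thus $\nabla(S^2)\equiv0$, and $S$ is constant. If $S\equiv0$, then $M$ is closed and totally umbilical, so $x(M)$ is a totally umbilical sphere.

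Suppose that $S>0$. Then $\nabla A\equiv0$. By Proposition \ref{prop:algebra}, we can write locally $\mathring A=B\otimes\xi$, where $\xi$ is a unit normal field and $B$ has exactly two distinct eigenvalues. The equation
$$
  0=\nabla\mathring A=\nabla B\otimes\xi+B\otimes\nabla^\perp\xi
$$
shows that $B$ and $\xi$ are parallel. Hence $h=\inner\HH\xi$ is locally constant, the normal field $\HH'=\HH-h\xi$ is globally defined and parallel, and
$$
  A=\left(B+\frac hng\right)\otimes\xi+\frac1ng\otimes\HH' .
$$
The first normal bundle is spanned by $\xi$ and $\HH'$, so it is parallel. By Erbacher's theorem \cite{Erbacher}, $x(M)$ lies in a totally geodesic submanifold of dimension $n+1$ if $\HH'=0$, and of dimension $n+2$ otherwise. In the latter case, $\HH'$ is a parallel umbilical normal field, so $x(M)$ lies in a totally umbilical hypersurface of that submanifold.

In both cases, $M$ is a hypersurface of an $(n+1)$-dimensional space form, with parallel shape operator $B+\frac hn\Id$ and two distinct principal curvatures. Such a hypersurface is a standard product \cite{Lawson}. The standard products in Euclidean and hyperbolic space are noncompact. Hence the space form is a sphere and $x(M)=\mathbb S^k(r_1)\times\mathbb S^{n-k}(r_2)$.

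It remains to prove the last assertion. The functions $S$ and $\Lambda$ are constant, so equality in \eqref{eq:main} gives $S=\Lambda$. Also $\Gamma=0$, $\mathring A_\HH=hB$ and $E=B^2$. Thus \eqref{eq:simons} reduces to
$$
  h\tr B^3=-\frac{n-2}{\sqrt{n(n-1)}}\,|h|\,|B|^3 .
$$
On the other hand, a trace-free matrix with two eigenvalues of multiplicities $k$ and $n-k$ satisfies
$$
  |\tr B^3|=\frac{|n-2k|}{\sqrt{nk(n-k)}}\,|B|^3 .
$$
So either $h=0$, which means that the product is minimal in the $(n+1)$-sphere, or $k\in\{1,n-1\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minimal}]
Here $c=1$ and $\HH=0$, so that $S=|A|^2\le n=\Lambda$. Hence equality holds in \eqref{eq:main}. If $S\equiv0$, then $x(M)$ is totally geodesic. Otherwise, in the preceding proof we have $h=0$ and $\HH'=0$. Therefore $x(M)$ is a minimal product of two spheres in a totally geodesic $\mathbb S^{n+1}$, that is, $x(M)=\mathcal C_{k,n-k}$ for some $k$.
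\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
In both cases the hypothesis is $S\le\frac{2n^2}{n+6}<n$. Take $\theta=4$ in \eqref{eq:combined}. Lemma \ref{lem:gradient} and \eqref{eq:algebra} give
$$
\begin{aligned}
  0&\le\int_M\left[(S-n)\left(S^2+4|\mathring E|^2\right)+\frac{6-n}{2n}S\left(S^2-|\sigma|^2\right)\right]d\mu\\
  &\le\int_M\left[\left(\frac{n+6}{2n}S-n\right)S^2-\frac{6-n}{2n}S|\sigma|^2\right]d\mu .
\end{aligned}
$$
The last integrand is negative wherever $S>0$. Hence $S\equiv0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shrinker}]
We first check that $M$ is minimal in the sphere of radius $r=\sqrt{n/\lambda}$ centered at the origin. If $|\HH|>0$ and $\HH/|\HH|$ is parallel, this is Smoczyk's theorem \cite{Smoczyk} for closed self-shrinkers of dimension at least two. If $|\HH|^2\ge n\lambda$, then
$$
  \frac12\Delta|x|^2=n+\inner x\HH=n-\frac{|\HH|^2}\lambda\le0 .
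$$
Hence $|x|$ is constant, $\HH=-\lambda x$ and $|\HH|^2=n\lambda$, which gives the same conclusion.

Let $\widetilde A$ be the second fundamental form of $r^{-1}x$ in the unit sphere. Then
$$
  r^2|A|^2=n+|\widetilde A|^2,\qquad r^2|\HH|^2=n^2 .
$$
The pinching condition is therefore equivalent to $|\widetilde A|^2\le n$. If $p=1$, then $x(M)$ is the sphere itself. If $p\ge2$, we apply Theorem \ref{thm:minimal} and dilate by $r$.
\end{proof}

\end{document}
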